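\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Real orbits and rationality]
{Real orbits and rationality \\ of homogeneous spaces over the real numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\newcommand{\ii}{\boldsymbol{i}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rk}{\operatorname{rk}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
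\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $Y$ be a smooth projective real variety with complex conjugation $\sigma$. We prove that the image of the mod~$2$ cohomology of $Y(\CC)/\sigma$ in the cohomology of $Y(\RR)$ is a stable birational invariant. This gives a topological obstruction to rationality over $\RR$ in every positive degree. For a quotient $G/S$ of a product of special unitary groups by a torus, we compute the invariant in degree~$4$ in combinatorial terms, using the Galois cohomology map which classifies real orbits. We obtain homogeneous spaces with connected stabilizer and connected real locus which are rational over $\CC$ but not stably rational over~$\RR$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X=G/H$ be a homogeneous space of a connected linear algebraic group over $\RR$. Two of its properties may be lost in passing from complex to real numbers. The group $G(\RR)$ need not be transitive on $X(\RR)$, and a birational parametrization of $X$ over $\CC$ need not have a real counterpart. The first defect is measured by Galois cohomology. It was described combinatorially by Cupit-Foutou and Timashev for symmetric spaces \cite{CFT}, correcting \cite{BJ}, and for spherical spaces of split groups \cite{CFT2}. Our subject is the second defect and its relation to the first.

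A smooth projective variety which is stably rational over $\RR$ has connected real locus. For surfaces which are rational over $\CC$, the converse is a theorem of Comessatti \cite{Com}. In higher dimension, irrationality has been proved by means of unramified cohomology, of intermediate Jacobians \cite{BW2,HT}, and of specialization over non-archimedean real closed fields \cite{BP,CTPS}. For $G/H$ with $H$ connected, the Picard lattice of a smooth compactification is flasque \cite{CTK}. Hence, if $G/H$ is rational over $\CC$, neither this lattice nor the Brauer group obstructs rationality over $\RR$. To our knowledge, no such space was known to be irrational over~$\RR$.

Our first result is a general obstruction, which depends only on the topology of the complex conjugation $\sigma$. For a smooth projective real variety $Y$, put
$$\B^*(Y)=\Img\bigl[\Ho^*(Y(\CC)/\sigma,\FF_2)\to\Ho^*(Y(\RR),\FF_2)\bigr].$$
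We prove that this ring is a stable birational invariant and that it vanishes in positive degrees if $Y$ is retract rational (Theorem~\ref{invariance}). Thus \emph{every mod~$2$ cycle of positive dimension on the real locus of a stably rational variety bounds in the quotient by conjugation}. For every $n\ge2$, this condition fails in degree $n$ on some variety which is rational over $\CC$ and has connected real locus.

We then take $X=G/S$, where $G$ is a product of compact special unitary groups and $S$ is a subtorus. Such a space is rational over $\CC$ and has a single real orbit. We determine $\B^4(X)$ completely from the map $\Ho^1(\RR,S)\to\Ho^1(\RR,G)$, whose fibers are the sets of real orbits on the twisted forms of $X$ (Theorem~\ref{degree4}). It follows that an explicit quotient
$$(SU_3\times SU_3\times SU_3\times SU_2\times SU_2)/S,\qquad\dim S=3,$$
is not retract rational over $\RR$. The same holds for almost all $SU_3^r/S$ in a wide range of dimensions. Finally, for every $d$ we find a space $G/S$ which is not retract rational over $\RR$, yet is rational over each extension of $\RR$ where $-1$ is a sum of $d$ squares (Theorem~\ref{levels}).

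Several ingredients come from earlier work. The filtration used in our proofs is that of Kalinin \cite{Kal}, and its behavior under direct images is known, cf.~\cite{BW1}. Restrictions of equivariant classes to the real locus are also studied in \cite{BL}. The argument with correspondences goes back to Bloch and Srinivas \cite{BS}. The image of $\Ho^*(Y(\CC))$ in $\Ho^*(Y(\RR))$, which contains $\B^*(Y)$, is considered in \cite{Ozan,Ban}; it is not a birational invariant. The unramified classes behind our homogeneous examples are of the kind used by Bogomolov \cite{Bog}, Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, Peyre \cite{Pey} and, with a constant entry in the symbols, Pirutka \cite{Pir}.

Section~\ref{notation} fixes notation. Section~\ref{loci} treats direct images and the extension of cohomology classes to compactifications. Section~\ref{Galois} gathers what we need about $G/S$ and its Galois cohomology. The theorems are proved in Section~\ref{results}.

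\section{Notation and conventions}
\label{notation}

\subsection{\relax}

Varieties are integral, quasi-projective and defined over $\RR$. All fields contain $\RR$. Cohomology has coefficients in $\FF_2$ unless others are indicated. A \emph{compactification} of a smooth variety $U$ is a smooth projective variety $Y$ containing $U$ as a dense open subset. Any two compactifications are dominated by a third one. Since $U(\RR)$ is dense in $Y(\RR)$, we have $Y(\RR)=U(\RR)$ whenever $U(\RR)$ is compact.

\subsection{\relax}
\label{rationality}

A variety is \emph{stably rational} if its product with some projective space is rational. It is \emph{retract rational} if a dense open subset of it is a retract of an open subset of a projective space. The first property implies the second. A smooth projective retract rational variety $Y$, over any field, is \emph{universally $\CH_0$-trivial}: the degree map $\CH_0(Y_K)\to\ZZ$ is bijective for every extension $K$ of the ground field \cite[Lemme~1.5]{CTP}.

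\subsection{\relax}

A field has \emph{level} at most $m$ if $-1$ is a sum of $m$ squares in it. We write $m\times\psi$ for the orthogonal sum of $m$ copies of a form $\psi$. If $m$ is a power of $2$, then $m\times\langle1\rangle$ is a Pfister form. In this case it is hyperbolic as soon as it is isotropic, and the nonzero sums of $m$ squares form a group. Our reference for quadratic forms is \cite{Lam}.

The diagonal Hermitian form over $F\otimes_{\RR}\CC$ with entries $a_j\in F^{\times}$ is denoted by $\langle a_1,\dots,a_n\rangle_h$. It is determined up to isometry by its \emph{trace form} $2\times\langle a_1,\dots,a_n\rangle$. The groups $U_n$ and $SU_n$ are those of the form $\langle1,\dots,1\rangle_h$ over~$\RR$.

\section{Generalities on real loci}
\label{loci}

In this section we relate the cohomology of a real variety to that of its real locus. The formalism is presented in detail in \cite[\S1]{BW1}.

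\subsection{Equivariant cohomology}

Let $\Ho^*_{\sigma}(Y)$ be the Borel equivariant cohomology of $Y(\CC)$ with respect to $\sigma$. It coincides with the \'etale cohomology of $Y$. The cohomology of a real point is $\FF_2[\rho]$, where $\rho$ has degree~$1$ and corresponds to the square class of $-1$. Restriction to the real locus is a ring homomorphism
$$\res:\Ho^*_{\sigma}(Y)\to\Ho^*(Y(\RR))[\rho].$$
In this subsection all varieties are smooth and projective. The ring $\B^*(Y)$ is defined as in the Introduction. It is clearly preserved by inverse images under morphisms.

\begin{lemma}\label{pure}
A class $z\in\Ho^j(Y(\RR))$ belongs to $\B^j(Y)$ if and only if $z=\res g$ for some $g\in\Ho^j_{\sigma}(Y)$.
\end{lemma}

\begin{proof}
Consider the projection of the Borel construction onto $Y(\CC)/\sigma$. Over $Y(\RR)$ it induces the inclusion $\Ho^*(Y(\RR))\subset\Ho^*(Y(\RR))[\rho]$. On cohomology relative to $Y(\RR)$ it induces an isomorphism, because $\sigma$ acts freely outside $Y(\RR)$. Hence the coboundaries of $z$ in the two exact sequences of pairs vanish simultaneously.
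\end{proof}

The next lemma is the source of birational invariance.

\begin{lemma}\label{push}
Let $f:Z\to Y$ be a morphism, $f_*$ be the Gysin map on the cohomology of real loci, and $z\in\B^j(Z)$. If $\dim Y=\dim Z$, then $f_*z\in\B^j(Y)$. If $\dim Y<\dim Z$, then $f_*z=0$.
\end{lemma}

\begin{proof}
Let $\iota_Y$ be the inclusion of $Y(\RR)$ in $Y(\CC)$. Its normal bundle is the tangent bundle of $Y(\RR)$, with $\sigma$ acting by $-1$. So $\res\circ\,\iota_{Y*}$ is multiplication by the equivariant Euler class
$$e_Y=\rho^{\dim Y}+w_1\rho^{\dim Y-1}+w_2\rho^{\dim Y-2}+\cdots,$$
where the $w_k$ are the Stiefel--Whitney classes of $Y(\RR)$. Invert $\rho$. Then $e_Y$ becomes a unit, and $\res$ becomes an isomorphism by the localization theorem \cite[Chap.\,3]{AP}. The same applies to $Z$.

Write $z=\res g$ with $g\in\Ho^j_{\sigma}(Z)$. After localization $g=\iota_{Z*}(e_Z^{-1}z)$, whence
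\begin{equation}\label{localization}
\res(f_*g)=e_Y\cdot f_*(e_Z^{-1}z)=\rho^{\dim Y-\dim Z}f_*z+(\text{lower powers of }\rho).
\end{equation}
The left-hand side contains no negative powers of $\rho$. If $\dim Y<\dim Z$, this forces $f_*z=0$. If the dimensions are equal, it forces $\res(f_*g)=f_*z$, and Lemma~\ref{pure} applies.
\end{proof}

If $f$ is birational, then $f_*1=1$, so that $f_*f^*$ is the identity. This holds in equivariant cohomology and on real loci. In particular, $f^*$ is injective in both cases.

\begin{lemma}[cf.\ \cite{Ben}]\label{level}
If $\RR(Y)$ has level at most $m$, then $\rho^{2m-1}=0$ in $\Ho^*_{\sigma}(Y)$.
\end{lemma}

\begin{proof}
There is a rational map from $Y$ to the quadric $x_0^2+\dots+x_m^2=0$ in $\PP^m$. By the preceding observation we may assume it to be a morphism. The conjugation acts freely on the complex points of the quadric, and the quotient is a manifold of dimension $2m-2$.
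\end{proof}

\subsection{Extension to a compactification}

Let $U$ be a smooth variety with function field $F$. We call a class in $\Ho^*_{\sigma}(U)$ \emph{extendable} if it comes from some compactification. The extendable classes form a subring containing $\rho$.

A class $t\in\Ho^1_{\sigma}(U)$ corresponds to an \'etale double cover, given generically by a square root of some $a\in F^{\times}$. The Bockstein operator of $\mu_4$ is $\Sq^1+\rho$. By the Kummer sequence, $t^2+\rho t$ is therefore the first Chern class of the line bundle attached to the cover. Line bundles extend to any compactification, so \emph{$t^2+\rho t$ is always extendable}.

\begin{lemma}\label{extend4}
Let $t=(t_1,\dots,t_s)$ be a tuple of classes in $\Ho^1_{\sigma}(U)$ and $\xi$ be a quadratic form in $s$ variables over $\FF_2$. Suppose that the image of $\theta=\rho\,\xi(t)$ in $\Ho^3(F)$ has zero residue at every divisorial valuation. Then $\xi(t)^2$ is extendable.
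\end{lemma}

\begin{proof}
For classes $x,y$ of degree $1$ we have
$$x^2y^2=(x^2+\rho x)(y^2+\rho y)+\Sq^1(\rho xy).$$
Thus it suffices to extend $\Sq^1\theta$.

Let $Y$ be a compactification. The residue of $\theta$ along a boundary divisor vanishes on a dense open subset of that divisor. By the Gysin sequence, $\theta$ extends to a class $\theta'$ on $Y\setminus Z$, where $Z\subset Y\setminus U$ is closed of codimension at least $2$. The coboundary $\delta\theta'$ lies in the fourth cohomology group of $Y$ with supports in $Z$. By purity, this group is spanned by the fundamental classes of the components of $Z$ of codimension $2$. These classes lift to the coefficients $\mu_4^{\otimes2}\simeq\ZZ/4$, so $\Sq^1$ kills them. Hence $\delta\Sq^1\theta'=\Sq^1\delta\theta'=0$, and $\Sq^1\theta'$ extends to $Y$.
\end{proof}

\begin{lemma}\label{extend}
Let $t\in\Ho^1_{\sigma}(U)$ be given generically by $a\in F^{\times}$, and let $m$ be a power of $2$. Suppose that every divisorial valuation $\nu$ with $\nu(a)$ odd has residue field of level at most $m$. Then $t^{2m}$ is extendable.
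\end{lemma}

\begin{proof}
Take a compactification $Y$ whose boundary is a simple normal crossing divisor. If $a$ has odd order along two boundary components, blow up their intersection. This separates them, and $a$ has even order along the exceptional divisor. After finitely many steps, the union $D$ of the components along which $a$ has odd order is smooth. By purity of the branch locus, $t$ extends to $Y\setminus D$.

The residue of $\rho^{2m-1}t$ in $\Ho^*_{\sigma}(D)$ is $\rho^{2m-1}$, which vanishes by Lemma~\ref{level}. Hence $\rho^{2m-1}t$ extends to $Y$. It remains to use the telescoping identity
\begin{equation*}
t^{2m}=\rho^{2m-1}t+\sum_{k=1,2,4,\dots,m}\rho^{2m-2k}(t^2+\rho t)^k.
\qedhere
\end{equation*}
\end{proof}

\section{Galois cohomology of quotients by tori}
\label{Galois}

From now on $G=SU_{n_1}\times\dots\times SU_{n_r}$ with all $n_i\ge2$, $S\simeq U_1^s$ is a subtorus of the diagonal torus, and $X=G/S$. Let $A$ be the $2$-torsion subgroup of $S$, written additively, and $V=\Hom(A,\FF_2)$. Thus $V$ is the character lattice of $S$ modulo~$2$. The elements of $\Sym^2V$ are the quadratic forms on $A$, and they are determined by their values.

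Let $\chi_{i1},\dots,\chi_{in_i}\in V$ be the weights of $A$ in the standard representation of the $i$-th factor. Their sum is zero. Put
$$q_i=\sum_{j<l}\chi_{ij}\chi_{il},\qquad q=(q_1,\dots,q_r):A\to\FF_2^r,$$
and let $R\subseteq\Sym^2V$ be the linear span of $q_1,\dots,q_r$.

\subsection{Real orbits}
\label{orbits}

For a field $F$, an element $a\in\Ho^1(F,A)$ is a homomorphism $V\to F^{\times}/F^{\times2}$. Its image in $\Ho^1(F,U_{n_i})$ is the Hermitian form
$$h_i(a)=\langle a(\chi_{i1}),\dots,a(\chi_{in_i})\rangle_h.$$
Since $\det:U_n(F)\to U_1(F)$ is surjective, $a$ becomes trivial in $\Ho^1(F,G)$ if and only if
\begin{equation}\label{trivial}
h_i(a)\simeq\langle1,\dots,1\rangle_h\qquad(i=1,\dots,r).
\end{equation}
By \cite[I.5.4]{Serre}, this holds exactly when $a$ is the class of the fiber of $G\to\widetilde X=G/A$ over an $F$-point.

For $F=\RR$ we have $\Ho^1(\RR,A)=\Ho^1(\RR,S)=A$. The class of $p\in A$ in $\Ho^1(\RR,G)$ is given by the numbers $k_i(p)$, where $2k_i(p)$ is the number of indices $j$ with $\chi_{ij}(p)=1$. Twisting the real structure by $p$ gives the homogeneous space
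$$X_p=G_p/S,\qquad G_p=\prod_iSU_{n_i-2k_i(p),\,2k_i(p)}.$$
By \cite[I.5.3--5.4]{Serre}, the $G_p(\RR)$-orbits on $X_p(\RR)$ correspond to the points of the fiber of $A\to\Ho^1(\RR,G)$ through $p$. Observe that
$$q_i(p)\equiv\binom{2k_i(p)}2\equiv k_i(p)\pmod2.$$
In particular, \emph{if all $n_i\le3$, then the fibers of $q$ are the sets of real orbits on the spaces $X_p$}.

Only $p=0$ has trivial class in $\Ho^1(\RR,G)$. Hence $X(\RR)=G(\RR)/S(\RR)$ and $\widetilde X(\RR)=G(\RR)/A$ are compact and connected. Each $\chi\in V$ defines a double cover of $\widetilde X$, and thus a class $t(\chi)\in\Ho^1_{\sigma}(\widetilde X)$. This cover splits over every real point, so $\res t(\chi)$ has no term in $\rho$. It is the class of the corresponding double cover of $G(\RR)/A$, which we denote again by~$\chi$.

\subsection{Birational models}

\begin{lemma}\label{cover}
The field $\RR(\widetilde X)$ is purely transcendental over $\RR(X)$.
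\end{lemma}

\begin{proof}
Squaring identifies $S/A$ with $S$. It makes $\widetilde X\to X$ an $S$-torsor, whose class is twice that of $G\to X$. Now $\Ho^1(F,U_1)$ is the quotient of $F^{\times}$ by the sums of two squares, so $\Ho^1(F,S)$ is killed by $2$ for every field $F$. Hence the torsor is generically trivial, and $S$ is rational.
\end{proof}

\begin{lemma}\label{quasisplit}
Let $d$ be a power of $2$ which divides the multiplicity of each weight of $S$ in each $\CC^{n_i}$. Then $X$ is rational over every field $K$ of level at most $d$. In particular, $X$ is always rational over $\CC$.
\end{lemma}

\begin{proof}
First we show that $S_K$ lies in a Borel subgroup of $G_K$. This is clear if $\ii\in K$. Otherwise, decompose the weight spaces into orthogonal copies of $d\times\langle1\rangle_h$. Each copy is hyperbolic over $K$, since its trace form $2d\times\langle1\rangle$ is. Choose a basis of a maximal isotropic subspace in each copy. This yields, for each $i$, an $S$-stable complete flag of isotropic subspaces. The stabilizer of these flags is a Borel subgroup.

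Let $T\supseteq S_K$ be a maximal torus of this Borel subgroup. The big cell gives an open subset of $X_K$ isomorphic to the product of $T/S_K$ and an affine space. The torus $T/S_K$ splits over $K(\ii)$. Therefore it is a product of split tori, norm one tori and Weil restrictions of $\mathbb G_m$ for this extension, all of which are rational.
\end{proof}

\subsection{Residues}

Let $\nu$ be a discrete valuation of a field $F$, trivial on $\RR$, with uniformizer $\pi$ and residue field $\kappa$. Any $a\in\Ho^1(F,A)$ can be written as $a(\chi)=\pi^{\chi(v)}u(\chi)$, where $v\in A$ and the $u(\chi)$ are classes of units. For an affine function $\varphi=\varepsilon+\chi$ on $A$, with $\varepsilon\in\FF_2$ and $\chi\in V$, put
$$\{\varphi\}=(-1)^{\varepsilon}\,\overline{u(\chi)}\in\kappa^{\times}/\kappa^{\times2}=\Ho^1(\kappa).$$
This is additive in $\varphi$. Each $\xi\in\Sym^2V$ gives a class $\xi(a)\in\Ho^2(F)$ and an affine function
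$$\partial_v\xi:p\mapsto\xi(p+v)+\xi(p).$$

\begin{lemma}\label{residue}
The residue of $\xi(a)$ at $\nu$ equals $\{\partial_v\xi\}$. If $a$ satisfies \eqref{trivial}, then $\rho\cdot\{\partial_vq_i\}=0$ in $\Ho^2(\kappa)$ for all $i$.
\end{lemma}

\begin{proof}
For $\xi=xy$ we have $\partial_v\xi=x(v)y+y(v)x+x(v)y(v)$, so the first claim is the formula for the tame symbol.

Let $J$ be the set of $j$ with $\chi_{ij}(v)=1$. It has $2k$ elements, where $k=k_i(v)$. The same formula gives $\partial_vq_i=k+\sum_{j\in J}\chi_{ij}$. Thus $\{\partial_vq_i\}$ is the signed discriminant of the quadratic form $\psi=\langle\overline{u(\chi_{ij})}\mid j\in J\rangle$. The second residue form of the trace form of $h_i(a)$ is $2\times\psi$, and it is hyperbolic by \eqref{trivial}. Its Clifford invariant is $\rho\cdot\{\partial_vq_i\}$, which therefore vanishes.
\end{proof}

\subsection{Cohomology of the real locus}

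Let $d$ be a power of $2$. Embed $G$ in $G_d=\prod_iSU_{dn_i}$ by taking $d$ copies of each standard representation, and put $X^{(d)}=G_d/S$, $\widetilde X^{(d)}=G_d/A$. The forms $q_i$ still refer to $G$.

\begin{lemma}\label{Borel}
The kernel of $\Sym^{4d}V\to\Ho^{4d}(\widetilde X^{(d)}(\RR))$ is spanned by $q_1^{2d},\dots,q_r^{2d}$. Furthermore, $\Ho^4(X(\RR))=\Sym^2V/R$, and this group is embedded in $\Ho^4(\widetilde X(\RR))$ by $\xi\mapsto\xi^2$.
\end{lemma}

\begin{proof}
Consider the spectral sequence of the fibration $\widetilde X^{(d)}(\RR)\to BA$ with connected fiber $G_d(\RR)$. The cohomology of the base is $\Sym V$. That of the fiber is an exterior algebra, with trivial action of $A$, whose generators transgress to the Chern classes $c_j$, $j\ge2$, of the standard representations \cite{Borel}. The total Chern class of the $i$-th representation is
$$\prod_j(1+\chi_{ij}^2)^d=1+q_i^{2d}+(\text{terms of degree}>4d).$$
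So all differentials before the $4d$-th vanish. The latter kills the decomposable elements of $\Ho^{4d-1}(G_d(\RR))$ and sends the generators to the $q_i^{2d}$. This proves the first claim.

The same argument for $X(\RR)\to BS$ gives the second claim, because $\Ho^4(G(\RR))=0$ and $BS$ has no odd cohomology. Finally, the map $\Ho^2(BS)=V\to\Ho^2(BA)$ is $\chi\mapsto\chi^2$. Injectivity follows from the first claim with $d=1$.
\end{proof}

\section{Results}
\label{results}

\subsection{A topological obstruction to rationality}

\begin{theorem}\label{invariance}
Let $Y$ and $Y'$ be smooth projective real varieties.
\begin{enumerate}
\item If $f:Y'\to Y$ is a dominant morphism and $\RR(Y')$ is purely transcendental over $\RR(Y)$, then $f^*:\B^*(Y)\to\B^*(Y')$ is an isomorphism. Consequently, the graded ring $\B^*(Y)$ is a stable birational invariant.
\item If $Y$ is universally $\CH_0$-trivial, for instance retract rational, then $\B^j(Y)=0$ for all $j>0$. Equivalently, the maps
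$$\Ho_j(Y(\RR))\to\Ho_j(Y(\CC)/\sigma),\qquad j>0,$$
are zero.
\end{enumerate}
\end{theorem}

\begin{proof}
The Borel--Haefliger class of an algebraic cycle in the cohomology of the real locus depends only on its rational equivalence class. It is compatible with inverse images and proper direct images \cite[\S1.6.2]{BW1}. Hence a cycle class $\Gamma$ of dimension $\dim Y$ on $Y\times Y'$ defines a map
$$\Gamma^*:\Ho^j(Y'(\RR))\to\Ho^j(Y(\RR)).$$
If $\Gamma$ is a subvariety and $Z$ is a resolution of it, with projections $\alpha$ to $Y$ and $\beta$ to $Y'$, then $\Gamma^*=\alpha_*\beta^*$.

If $\alpha$ is dominant, then $\Gamma^*$ maps $\B^*(Y')$ to $\B^*(Y)$ by Lemma~\ref{push}. Otherwise we can choose $Z$ so that $\alpha$ factors through a resolution of its image. That resolution has smaller dimension than $Z$, so $\Gamma^*$ kills $\B^*(Y')$ by the same lemma. In view of the localization sequence for Chow groups, \emph{the restriction of $\Gamma^*$ to $\B^*(Y')$ depends only on the generic fiber of $\Gamma$ in $\CH_0(Y'_{\RR(Y)})$}.

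We prove (2). Since $Y$ has a zero-cycle of degree one, it has a real point $y$. The diagonal and $Y\times\{y\}$ have the same generic fiber in $\CH_0(Y_{\RR(Y)})$. The former acts as the identity, and the latter acts as zero in positive degrees.

We prove (1). The generic fiber of $f$ is rational, so $f$ has a rational section. Let $\Gamma\subset Y\times Y'$ be the closure of its graph. Then $\alpha$ is birational and $f\beta=\alpha$, so $\Gamma^*f^*$ is the identity. The map $f^*\Gamma^*$ is induced by the inverse image of $\Gamma$ on $Y'\times Y'$. The generic fibers of this cycle and of the diagonal are two $\RR(Y')$-points of the generic fiber of $f$. They are rationally equivalent by \ref{rationality}. Hence $f^*\Gamma^*$ is the identity on $\B^*(Y')$. The last assertion of (1) follows by resolution of indeterminacies.
\end{proof}

If $U$ is smooth and $U(\RR)$ is compact, the theorem shows that all compactifications of $U$ define the same subring of $\Ho^*(U(\RR))$. We denote it by $\B^*(U)$.

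\begin{remark}
The ring $\B^*(Y)$ depends only on the manifold $Y(\CC)$ with its involution. So if it is nonzero in some positive degree, then no smooth projective real deformation of $Y$ is retract rational.
\end{remark}

The obstruction has the following geometric form.

\begin{corollary}\label{transversal}
Let $M\subset Y(\CC)$ be a closed $\sigma$-stable $C^{\infty}$ submanifold of real codimension $j>0$ which is transversal to $Y(\RR)$. Then the class of $M\cap Y(\RR)$ in $\Ho^j(Y(\RR))$ belongs to $\B^j(Y)$. In particular, it vanishes if $Y$ is retract rational.
\end{corollary}

\begin{proof}
Let $g\in\Ho^j_{\sigma}(Y)$ be the equivariant class of $M$. By transversality, $\res g$ is the equivariant class of $M\cap Y(\RR)$ in $Y(\RR)$. Since $\sigma$ acts trivially on $Y(\RR)$, this is the ordinary class.
\end{proof}

\begin{example}
For $n\ge2$, let $W$ be the smooth affine variety
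$$y_1^2+\dots+y_n^2=(x^2-1)(4-x^2).$$
Its real locus consists of two $n$-spheres, lying over $[-2,-1]$ and $[1,2]$. The points with $x\in[-1,1]$ and $y\in\ii\RR^n$ form a third sphere $M\subset W(\CC)$. It is $\sigma$-stable and meets each real sphere transversally in one point. Hence $\B^n(W)$ contains a class which is nonzero on both real spheres.

Substituting $x=z_1^2+z_2^2$, we get a smooth affine variety $U$ of dimension $n+1$. It is rational over $\CC$, since its equation is linear in $y_1+\ii y_2$. Its real locus is the product of an $n$-sphere and a circle, and $U(\RR)\to W(\RR)$ is the projection onto the sphere over $[1,2]$. Thus $U(\RR)$ is connected, but $\B^n(U)\ne0$, and $U$ is not retract rational.
\end{example}

\subsection{Combinatorial description in degree four}

We return to $X=G/S$. Let $Q\subseteq\Sym^2V$ be the space of quadratic forms $\xi$ such that, for all $p,p'\in A$,
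\begin{align}
q(p)=q(p')&\implies\xi(p)=\xi(p'),\label{a}\\
q(p+p')=q(p)+q(p')&\implies\xi(p+p')=\xi(p)+\xi(p').\label{b}
\end{align}
Clearly $R\subseteq Q$.

\begin{theorem}\label{degree4}
The subgroup $\B^4(X)$ of $\Ho^4(X(\RR))=\Sym^2V/R$ equals $Q/R$. In particular, $X$ is not retract rational over $\RR$ if $Q\ne R$.
\end{theorem}

\begin{proof}
By Lemma~\ref{cover} and Theorem~\ref{invariance}, the inverse image maps $\B^4(X)$ onto $\B^4(\widetilde X)$. By Lemma~\ref{Borel}, we thus have to show that $\xi\in Q$ if and only if $\xi^2\in\B^4(\widetilde X)$.

Suppose that $\xi\in Q$, and let $v\in A$. Every linear functional on the space of affine functions on $A$ has the form $\varphi\mapsto\varphi(p)$ or $\varphi\mapsto\varphi(p)+\varphi(0)$. If it kills all the $\partial_vq_i$, then it kills $\partial_v\xi$, by \eqref{a} in the first case and by \eqref{b} in the second. Hence $\partial_v\xi$ is a linear combination of the $\partial_vq_i$.

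Let $a$ be the class of the generic fiber of $G\to\widetilde X$. It satisfies \eqref{trivial}. By Lemma~\ref{residue}, all residues of $\rho\,\xi(a)$ vanish. By Lemma~\ref{extend4}, the class $\xi(t)^2\in\Ho^4_{\sigma}(\widetilde X)$ is extendable. Its restriction to the real locus is $\xi^2$ by \ref{orbits}. So $\xi^2\in\B^4(\widetilde X)$ by Lemma~\ref{pure}.

Conversely, suppose that $\xi^2\in\B^4(\widetilde X)$. We test this class on two rational varieties $Z_{\varepsilon}$, $\varepsilon=0,1$. Let $Z_{\varepsilon}$ be the $\PP^3$-bundle over $\PP^3$ with homogeneous coordinates $y\in\mathbb A^4$ and $z_1,z_2\in\mathbb A^2$, where $y\ne0$, $(z_1,z_2)\ne0$, and
$$(y,z_1,z_2)\sim(\lambda y,\mu z_1,\lambda^{-\varepsilon}\mu z_2).$$
Writing $|\cdot|^2$ for the sum of the squares of the coordinates, put
$$u=|z_1|^2+|y|^{2\varepsilon}|z_2|^2,\qquad w=u^{\varepsilon}|y|^2.$$
These are sections of squares of line bundles. They define \'etale double covers of the open set $uw\ne0$, which contains all real points. Let $\eta,\zeta\in\Ho^1(Z_{\varepsilon}(\RR))$ be the classes of these covers. By the projective bundle formula, $\Ho^*(Z_{\varepsilon}(\RR))$ is generated by $\eta,\zeta$ with defining relations
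\begin{equation}\label{relations}
\eta^4=\zeta^4=0\quad(\varepsilon=0),\qquad
\eta^4+\zeta^4=\eta^2\zeta^2=0\quad(\varepsilon=1).
\end{equation}

Take $p,p'\in A$ satisfying the hypothesis of \eqref{b} if $\varepsilon=0$, and that of \eqref{a} if $\varepsilon=1$. Define $a\in\Ho^1(\RR(Z_{\varepsilon}),A)$ by $a(\chi)=u^{\chi(p)}w^{\chi(p')}$. We claim that $a$ satisfies \eqref{trivial}.

Fix $i$. Let $m_{10},m_{01},m_{11}$ be the numbers of indices $j$ for which $(\chi_{ij}(p),\chi_{ij}(p'))$ equals $(1,0),(0,1),(1,1)$, respectively. These three numbers have the same parity, because the weights add up to zero. Put $[x]=\langle x\rangle_h-\langle1\rangle_h$ in the Grothendieck group of Hermitian forms. By Witt cancellation, the claim amounts to
\begin{equation}\label{Witt}
m_{10}[u]+m_{01}[w]+m_{11}[uw]=0.
\end{equation}
Passing to trace forms, we see that $2[x]=0$ if $x$ is a sum of four squares, and $4[x]=0$ if $x$ is a sum of eight squares.

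Let $\varepsilon=0$. Since $q_i(p+p')+q_i(p)+q_i(p')\equiv m_{10}+m_{01}+m_{11}$, the three numbers are even. Also $u$, $w$ and $uw$ are sums of four squares, whence \eqref{Witt}.

Let $\varepsilon=1$. The equality $q_i(p)=q_i(p')$ means that $m_{10}\equiv m_{01}\pmod4$. Up to squares $uw=|y|^2$, so $2[uw]=0$. Since $u$ is a sum of six squares, $4[u]=0$. The form $\langle1,uw\rangle_h$ represents $u$, hence is isometric to $\langle u,w\rangle_h$, so that $[u]+[w]=[uw]$. The left-hand side of \eqref{Witt} is therefore
$$(m_{10}-m_{01})[u]+(m_{01}+m_{11})[uw]=0.$$
This proves the claim.

Thus $a$ is induced from $G\to\widetilde X$ by a rational map $Z_{\varepsilon}\dashrightarrow\widetilde X$. Resolve it to a morphism $f$ from a smooth projective variety $Z'$, birational over $Z_{\varepsilon}$, to a compactification of $\widetilde X$. The $A$-torsor defined by $u,w$ and the inverse image of $G\to\widetilde X$ are both defined on an open subset of $Z'$ containing $Z'(\RR)$. They are generically isomorphic, hence isomorphic. So $f^*\xi^2$ is the inverse image of
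$$\xi(p)\,\eta^4+\bigl(\xi(p+p')+\xi(p)+\xi(p')\bigr)\,\eta^2\zeta^2+\xi(p')\,\zeta^4\in\Ho^4(Z_{\varepsilon}(\RR)).$$
But $f^*\xi^2\in\B^4(Z')=0$ by Theorem~\ref{invariance}, and $\Ho^*(Z_{\varepsilon}(\RR))$ injects into $\Ho^*(Z'(\RR))$. Hence the displayed class is zero. By \eqref{relations}, this is the conclusion of \eqref{b} for $\varepsilon=0$ and that of \eqref{a} for $\varepsilon=1$.
\end{proof}

A square $\chi^2$ takes the same values as $\chi$, so it always satisfies \eqref{b}. Together with \ref{orbits}, this gives a criterion in terms of real orbits.

\begin{corollary}\label{criterion}
Let $G$ be a product of copies of $SU_2$ and $SU_3$. Suppose that $\chi\in V$ is constant on the set of real orbits of each twisted form $X_p$, and that $\chi^2\notin R$. Then $X$ is not retract rational over~$\RR$.
\end{corollary}

\begin{example}\label{27}
Let $G=SU_3^3\times SU_2^2$. Embed $S=U_1^3$ by sending $(\tau_1,\tau_2,\tau_3)$ to the three matrices
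$$\diag(\tau_j,\tau_l,\tau_j^{-1}\tau_l^{-1}),\qquad1\le j<l\le3,$$
and to the two matrices
$$\diag(\tau_1\tau_2^{-1},\tau_1^{-1}\tau_2),\qquad\diag(\tau_2\tau_3^{-1},\tau_2^{-1}\tau_3).$$
Then $\dim X=27$. In the coordinates $x_1,x_2,x_3$ on $A$, the forms $q_i$ are
$$x_j^2+x_jx_l+x_l^2\quad(j<l),\qquad x_1^2+x_2^2,\qquad x_2^2+x_3^2.$$
The values of the last two determine a point of $A$ up to translation by $(1,1,1)$. The sum of the first three is $x_1x_2+x_1x_3+x_2x_3$, whose value changes under this translation. Hence $q$ is injective: each $X_p$ has a single real orbit.

Each $q_i$ contains an even number of squares $x_j^2$, so $x_1^2\notin R$. By Corollary~\ref{criterion}, \emph{$X$ is not retract rational over $\RR$}, although it is rational over~$\CC$.

The five forms are linearly independent, so $Q=\Sym^2V$ and $\B^4(X)=\FF_2$. For the power $X^n$, condition \eqref{b} excludes the monomials which mix different factors, and we get $\B^4(X^n)=\FF_2^n$. Thus no two powers of $X$ are stably birational over~$\RR$.
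\end{example}

Irrationality is in fact typical. A homomorphism from $U_1^s$ to the diagonal torus of $SU_3^r$ is given by $2r$ characters, the first two diagonal entries in each factor. Let $x_i,y_i\in\FF_2^s$ be their reductions modulo~$2$.

\begin{corollary}
Let $3s\le r\le s^2/4$, and choose the $x_i,y_i$ independently and uniformly at random. With probability tending to $1$ as $s\to\infty$, every homomorphism with these reductions has an image $S$ such that $SU_3^r/S$ is not retract rational over~$\RR$.
\end{corollary}

\begin{proof}
Here $q_i=x_i^2+x_iy_i+y_i^2$ vanishes at $p$ only if $x_i(p)=y_i(p)=0$. For $p\ne p'$, the probability that $q_i(p)=q_i(p')$ is $5/8$ if both points are nonzero, and $1/4$ otherwise. So $q$ fails to be injective with probability at most $4^s(5/8)^{3s}$, which tends to~$0$. When $q$ is injective, the homomorphism has finite kernel of odd order, so passing to its image changes neither $A$ nor~$V$.

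By Corollary~\ref{criterion}, it now suffices that $R$ contain no nonzero square. This holds if the polar forms $x_i\wedge y_i$ are linearly independent. For an alternating form $\beta$ on $V$, the mean value of $(-1)^{\beta(x,y)}$ is $2^{-\rk\beta}$. By orthogonality of characters, the expected number of nontrivial linear relations among the $x_i\wedge y_i$ is
$$2^{-s(s-1)/2}\sum_{\beta}\bigl((1+2^{-\rk\beta})^r-1\bigr).$$
There are at most $2^{s^2/10}$ forms of rank at most $s/10$, and each gives a term at most $2^{s^2/4}$. Every other term is at most $(1+2^{-s/10})^r-1$. Hence the expected number tends to~$0$.
\end{proof}

\subsection{Obstructions of higher degree}

\begin{theorem}\label{levels}
Let $d$ be a power of $2$ and $S$ be the torus of Example~\ref{27}, embedded by $d$ copies of each standard representation. Then
$$X^{(d)}=(SU_{3d}^3\times SU_{2d}^2)/S$$
is rational over every extension of $\RR$ of level at most $d$. However, $\B^{4d}(X^{(d)})\ne0$, so $X^{(d)}$ is not retract rational over~$\RR$.
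\end{theorem}

\begin{proof}
The first claim is Lemma~\ref{quasisplit}. By Lemma~\ref{cover} and Theorem~\ref{invariance}, we may replace $X^{(d)}$ by $\widetilde X^{(d)}$ in the second. Let $a$ be the class of the generic fiber of $G_d\to\widetilde X^{(d)}$, and put $a_j=a(x_j)$. By \eqref{trivial}, each of the quadratic forms
$$2d\times\langle a_j,a_l,a_ja_l\rangle\quad(j<l),\qquad4d\times\langle a_1a_2\rangle,\qquad4d\times\langle a_2a_3\rangle$$
is isometric to a sum of squares. So its second residue form at any divisorial valuation $\nu$ is hyperbolic.

Suppose that $\nu(a_1)$ is odd. We show that the residue field $\kappa$ has level at most $2d$. If $\nu(a_1a_2)$ or $\nu(a_2a_3)$ is odd, then $4d\times\langle1\rangle$ is hyperbolic over $\kappa$, and we are done. Otherwise $a_j=\pi u_j$ up to squares for all three $j$, with units $u_j$. Then the forms $2d\times\langle\bar u_j,\bar u_l\rangle$ are hyperbolic. Hence
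$$-\bar u_1\bar u_2,\qquad-\bar u_1\bar u_3,\qquad-\bar u_2\bar u_3$$
are sums of $2d$ squares. So is their product, which is $-1$ times a square.

By Lemma~\ref{extend} with $m=2d$, the class $t(x_1)^{4d}$ is extendable. Therefore $x_1^{4d}\in\B^{4d}(\widetilde X^{(d)})$. Since $x_1^2\notin R$, the polynomial $x_1^{4d}$ is not a linear combination of the $q_i^{2d}$. By Lemma~\ref{Borel}, its class is nonzero.
\end{proof}

\begin{remark}
No unramified cohomology group $\Ho^j_{\mathrm{nr}}(-,\FF_2)$ of fixed degree detects all these spaces, even after extending the ground field to some $K$. Indeed, an unramified class on $X^{(d)}_K$ which vanishes at the base point dies over the function field of the quadric $2d\times\langle1\rangle$. For $2^j\le d$, passing to the function field of this Pfister quadric is injective on $\Ho^j$ \cite{OVV}, so the class is zero.
\end{remark}

We do not claim that the vanishing of $\B^j$ for all $j>0$ implies rationality. Our homogeneous examples are not spherical, and we have not been able to decide whether every symmetric space with a real point is rational over $\RR$. The question is unresolved here even for quotients of a product of two-dimensional spheres by a group of antipodal maps of the factors.

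\end{document}
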